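\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}
\title[Dynamic scaling for the Allen--Cahn equation]{Dynamic scaling through
hierarchical coalescence for the Allen--Cahn equation on the line}
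\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long time behavior of the one dimensional Allen--Cahn equation with a
random, sign symmetric initial datum. Nagai and Kawasaki predicted in 1986 that
domains grow like $\log t$ and that their rescaled lengths acquire a universal law.
We prove this for moving averages of independent variables which are nowhere
steeper than the stationary kink. As $t\to\infty$, with the equation and the
initial law fixed, the zeros of the solution divided by $\log t$ converge to a
stationary renewal process whose interval law has Laplace transform
$\tanh(\frac12\int_1^\infty e^{-zx}x^{-1}dx)$. The two-time autocorrelation converges
to a non-trivial function of the ratio of the logarithms of the times. The proof
approximates the equation by a hierarchical coalescence process, as Faggionato,
Martinelli, Roberto and Toninelli did for the East model. Here there is neither a
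small parameter nor a renewal structure. We replace the first by a Lyapunov
functional for the linearized flow, and the second by a proof that the
coalescence process creates independence from any symmetric mixing state.

\medskip\noindent\emph{Mathematics Subject Classification:} 35K57, 35R60, 60K35,
82C26.

\noindent\emph{Keywords:} Allen--Cahn equation, coarsening, coalescence,
metastability, aging, universality.
\end{abstract}
\maketitle

\section{Introduction}

A system with two symmetric phases, quenched from a disordered state, breaks up
into domains which then grow. The \emph{dynamic scaling hypothesis} asserts that
late patterns are statistically identical up to a change of length scale, and that
they forget the short range details of the initial state \cite{Br}. The basic
model without conservation law is the Allen--Cahn, or time dependent
Ginzburg--Landau, equation with a random initial datum. On the line it reads
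\begin{equation}\label{AC}
u_t=u_{xx}+f(u),\qquad f(u)=\tfrac12u(1-u^2).
\end{equation}

After a transient the solution should be close to $\pm1$, except near isolated
walls where it has the profile $\pm\tanh(x/2)$. Two neighboring walls at distance
$\ell$ attract each other with a force of order $e^{-\ell}$. This suggests the
following scenario.
\begin{enumerate}[(i)]
\item A domain of length $\ell$ lives for a time $e^{\ell}$. Different lengths thus
correspond to widely separated time scales, and at time $t$ the shortest domains
have length about $\log t$.
\item Domains disappear in order of length. Each merges with its two neighbors,
while the other walls stay where they are.
\item If consecutive lengths are independent, their law obeys a closed equation,
which has an explicit self-similar solution.
\end{enumerate}
In this way Nagai and Kawasaki \cite{NK} predicted the limiting statistics of
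\eqref{AC}; see also \cite{RB,BDG} and the lectures \cite{Pe}.

Rigorous work has addressed the two ends of this argument separately. The slow
motion and annihilation of finitely many well separated walls are described in
\cite{CP1,FH,Ch,OR}, and Eckmann and Rougemont \cite{ER} treat suitably prepared
data with infinitely many walls. The closed equation in (iii) was studied by Carr
and Pego \cite{CP2}, and Gallay and Mielke \cite{GM} proved convergence to its
self-similar solution. Faggionato, Roberto and Toninelli \cite{FRT}, extending
\cite{FMRT2}, obtained such limits for hierarchical coalescence processes with
triple merges. These convergence results start from independent lengths. The
equation with random data has been analyzed in dimension at least two, where
interfaces move by curvature \cite{HLR}. As far as we know, the prediction of
\cite{NK} has not been proved for \eqref{AC} with any initial law.

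In this paper we prove it (Theorem \ref{main}), together with aging (Theorem
\ref{aging}). The strategy comes from the work of Faggionato, Martinelli, Roberto
and Toninelli on the East model \cite{FMRT1}. They use long domains to reduce to a
finite volume, use the separation of time scales to replace the dynamics by a
hierarchical coalescence process (HCP), and read off the result from an identity
for Laplace transforms. They start from a renewal measure, and they send the
temperature to zero before letting the number of epochs grow.

Neither feature is available for \eqref{AC}. The zeros of the solution are not a
renewal process. Moreover, at every scale there are neighboring domains of almost
equal length, for which rule (ii) fails. We therefore start a new HCP for each
observation time $e^L$, at the earlier time $\exp(L^{0.99})$. This requires two
results. The first is that the solution at time $e^L$ is essentially determined by
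the data within distance $L^{1+o(1)}$ (Theorem \ref{range}). Its main tool is a
Lyapunov functional (Proposition \ref{lyap}), which shows that short domains and
displaced walls can be observed only where the solution is very sensitive to a
bias in the datum. The second is that the HCP has the same limit from every
symmetric mixing initial state (Theorem \ref{univ}). The independence assumed in
(iii) thus becomes a conclusion.

\tableofcontents

\section{The Allen--Cahn flow: definition and main results}

We consider the bounded solution of \eqref{AC} on $\R\times[0,\infty)$ with datum
\[
u_0(x)=\sum_{k\in\Z}\xi_k\,g(x/\lambda-k),\qquad \lambda>0,
\]
under the following assumptions.
\begin{enumerate}[(H1)]
\item $g\ge0$ is Lipschitz with compact support, and $\sum_kg(\cdot-k)>0$
everywhere.
\item The $\xi_k$ are i.i.d., symmetric and bounded, with a density of bounded
variation on $\R$.
\item Almost surely $|u_0'|\le\frac12(1-u_0^2)$ and $|u_0|\le a_0$, for a constant
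$a_0<1$.
\end{enumerate}
Constants $c,C>0$ may depend on these data and change from line to line.

\begin{Remark}
The kink $\tanh(x/2)$ satisfies the gradient bound in (H3) with equality. Given
(H1) and (H2), assumption (H3) holds if the amplitude of the $\xi_k$ is small, and
also if $|u_0|\le a_0$ and $\lambda$ is large. An example is the linear interpolation
of independent uniform variables in $[-\frac12,\frac12]$ placed on $3\Z$.
\end{Remark}

\subsection{The distance variable}
Write $u=\tanh(r/2)$ and $\omega=\frac12(1-u^2)$. Then $du/dr=\omega$,
$f=u\omega$, $f'=3\omega-1$, and \eqref{AC} becomes
\begin{equation}\label{req}
r_t=r_{xx}+u\,(1-r_x^2).
\end{equation}
Decorated symbols such as $\tilde u,\tilde r$ are always related in the same way.
We call $u$ \emph{admissible} if $|r_x|\le1$, that is, if
$w_\pm=\omega\pm u_x\ge0$. This is the gradient bound of Modica \cite{Mo}. It is
preserved by the flow, as in \cite{Il}, because
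$(\partial_t-\partial_{xx})w_\pm=(f'(u)-w_\mp)w_\pm$.

Put $u^{[\alpha]}=\tanh((r+\alpha)/2)$. If $u$ is an admissible solution and
$\alpha\ge0$, then $u^{[\alpha]}$ is a subsolution, by \eqref{req}. The comparison
principle gives
\begin{equation}\label{gain}
\tilde r(\cdot,0)\ge r(\cdot,0)+\alpha\quad\Longrightarrow\quad
\tilde r(\cdot,t)\ge r(\cdot,t)+\alpha\quad\text{for all }t.
\end{equation}

We denote by $u^\theta$ the solution with datum $r_0+\theta$. For a compact interval
$I$, let $u^{I,\pm}$ be the solution with datum $r_0(x_I)\pm\dist(x,I)$, where $x_I$
is the point of $I$ closest to $x$. These are the largest and the smallest
admissible solutions whose datum equals $u_0$ on $I$. They are increasing functions
of the $\xi_k$ with $\dist(\lambda k,I)\le C$, and they approach $u$ monotonically as
$I$ grows. By symmetry $\E[u^{I,+}-u]=\E[u-u^{I,-}]$.

\subsection{Main results: dynamic scaling and aging}

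\begin{Theorem}[Limiting statistics of the domains]\label{main}
Assume (H1)--(H3). As $t\to\infty$, the set $\{x/\log t:\ u(x,t)=0\}$ converges in
law, as a point process, to the stationary renewal process whose interval law
$\mu$ is given by
\begin{equation}\label{law}
\int e^{-zx}\mu(dx)=\tanh\Big(\frac12\int_1^\infty\frac{e^{-zx}}{x}\,dx\Big),
\qquad z>0.
\end{equation}
\end{Theorem}

The law $\mu$ is supported on $[1,\infty)$ and has density $1/(2x)$ on $[1,3]$. Its
mean is $2e^{\gamma_E}\approx3.56$, where $\gamma_E$ is Euler's constant.

\begin{Theorem}[Scaling limit and aging]\label{aging}
There are random functions $\Sigma_s:\R\to\{\pm1\}$, $s>0$, such that for every
initial law satisfying (H1)--(H3) the following holds.
\begin{enumerate}[(i)]
\item For all $s_1,\dots,s_k>0$, the functions $x\mapsto u(Lx,e^{s_iL})$ converge
jointly in law, in $L^1_{\rm loc}(\R)$, to the $\Sigma_{s_i}$ as $L\to\infty$.
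\item For every $x\in\R$ and $s\ge1$,
\[
\lim_{t\to\infty}\E[u(x,t)u(x,t^s)]=\mathcal C(s):=\E[\Sigma_1(0)\Sigma_s(0)].
\]
Moreover $\mathcal C(s)<1$ for $s>1$, and $\mathcal C(s)\to1$ as $s\downarrow1$.
\end{enumerate}
\end{Theorem}

Both theorems are deduced in Section \ref{sec:final} from the results stated in
the next section.

\section{Hierarchical coalescence and the Allen--Cahn flow}

\subsection{Domains and cells}

\begin{Definition}
A \emph{coloring} is a right-continuous function $\sigma:\R\to\{\pm1\}$ whose jumps,
called \emph{walls}, form a locally finite set which is unbounded in both
directions. A \emph{domain} is an interval between consecutive walls. The coloring
is \emph{generic} if no wall is the midpoint of two others.
\end{Definition}

Fix a generic coloring, a scale $s\in(0,\infty]$, and a compact interval $W$ whose
endpoints are walls. Partition $W$ into \emph{blocks}, which initially are its
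domains. A block is \emph{removable} if it has two neighbors in $W$, is shorter than
both, and is shorter than $s$. A \emph{move} merges a removable block with its two
neighbors and gives their color to the union. Two removable blocks are never
adjacent, and the corresponding moves commute. Hence all maximal sequences of
moves end in the same partition, whose elements we call the \emph{final blocks}.
This independence of the order is also the starting point of \cite{BBLN}.

\begin{Definition}
$W$ is an \emph{$s$-cell} if it has a single final block. It is a \emph{stable}
$s$-cell if moreover $|W|\ge s$. A \emph{cell} is an $\infty$-cell.
\end{Definition}

Every block produced by moves is an $s$-cell, and any $s$-cell inside $W$ can be
turned into a block before other moves are made. A cell of length at most $3s$ is
an $s$-cell.

\begin{Lemma}\label{cells}
Let $s<\infty$.
\begin{enumerate}[(a)]
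\item A stable $s$-cell contained in $W$ lies in a final block of the same color.
In particular, overlapping stable $s$-cells have the same color.
\item If $W$ begins and ends with stable $s$-cells, all its final blocks are stable.
\item If $J,J'$ are disjoint $s$-cells of the same color and
$\dist(J,J')<\min(|J|,|J'|,s)$, their convex hull is an $s$-cell.
\item Let $\cA$ be the set of right endpoints of stable $s$-cells. Given that
$c\in\cA$, the set $\cA\cap(c,\infty)$ is determined by $\sigma|_{[c,\infty)}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In each case we first turn the given cells into blocks. For (a), a block of length
at least $s$ is never removable. For (b), otherwise the shortest final block would
be removable, by genericity. For (c), if there were final blocks inside the gap,
the shortest of them would be removable. So there are none, and two blocks of the
same color cannot be adjacent.

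For (d), let $[a,c]$ be stable and let $z>c$ be a wall. We claim that $z\in\cA$ if
and only if the last final block of $[a,z]$ is stable. This suffices, because the
moves do not depend on the value of $c-a\ge s$. One implication is trivial.
Conversely, let $[a',z]$ be stable. If $a'\ge a$, use (a). If $a'<a$, first make all
moves in $[a,z]$. The first final block $B$ of $[a,z]$ is stable, so later moves in
$[a',z]$ can remove only blocks to the left of $B$. As only one block remains,
$B=[a,z]$.
\end{proof}

\subsection{The hierarchical coalescence process and its limiting behavior}
Let $\Phi_s\sigma(x)$ be the color of a stable $s$-cell $[a,b]$ with $a\le x<b$, and
let it be $0$ if there is none. We call $(\Phi_s\sigma)_{s>0}$ the HCP started from
$\sigma$. By Lemma \ref{cells}, between two stable $s$-cells $\Phi_s\sigma$ takes the
values $\pm1$ and its domains are stable $s$-cells. Thus $\Phi_s$ applies rule (ii)
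of the introduction until no domain is shorter than $s$.

For a random coloring, let $\alpha(d)$ be the supremum of
$|\P(E\cap E')-\P(E)\P(E')|$ over $x\in\R$ and over events $E,E'$ determined by its
restrictions to $(-\infty,x]$ and $[x+d,\infty)$.

\begin{Theorem}[Universality of the HCP]\label{univ}
Let $\sigma_n$ be random generic colorings. Assume that the law of $\sigma_n$ is
invariant under change of sign and under translation by some $h_n>0$, that
$h_n\to0$, and that $\alpha_n(d)\to0$ for every $d>0$. Then the $\Phi_s\sigma_n$
converge in law in $L^1_{\rm loc}$, jointly for finitely many $s$, to jointly
stationary colorings $\Sigma_s$. The law of the limit is determined by the
following properties: $\Sigma_s$ is sign symmetric, its walls form a stationary
renewal process whose interval law is $\mu$ dilated by $s$, and
$\Sigma_s=\Phi_s\Sigma_{s'}$ for $s'<s$.
\end{Theorem}

Since walls are at least $s$ apart, convergence in $L^1_{\rm loc}$ includes
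convergence of the walls.

\subsection{Allen--Cahn flow and HCP: approximation results}

\begin{Theorem}[Finite volume approximation]\label{range}
Let $a>1$, and write $I=[x-L^a,x+L^a]$. Then, as $L\to\infty$,
\begin{equation}\label{rangeeq}
\sup_{x\in\R}\ \sup_{t\le e^L}\ \E\big[u^{I,+}(x,t)-u^{I,-}(x,t)\big]=O(L^{-A})
\quad\text{for every }A.
\end{equation}
\end{Theorem}

\begin{Theorem}[Approximation by the HCP]\label{approx}
On an extension of the probability space there are colorings $\sigma^L$ such that
$\sigma^L(L\,\cdot)$ satisfies the assumptions of Theorem \ref{univ} as $L\to\infty$,
and such that the following holds. Fix $s,K>0$, and let $\mathcal W$ be the set of
walls of $\Phi_{sL}\sigma^L$. With probability tending to one:
\begin{enumerate}[(i)]
\item $\Phi_{sL}\sigma^L(x)\,r(x,e^{sL})\ge\dist(x,\mathcal W)-L^{1/10}$ for all
$|x|\le KL$;
\item $u(\cdot,e^{sL})$ has exactly one zero within distance $2L^{1/10}$ of each
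point of $\mathcal W\cap[-KL,KL]$.
\end{enumerate}
\end{Theorem}

\section{Preliminary results for the Allen--Cahn flow}

We will use repeatedly that a small bias hardly changes the law of the datum in a
finite interval. Let $u^{I,\pm,\e}$ be defined like $u^{I,\pm}$, with $r_0+\e$ in
place of $r_0$.

\begin{Lemma}\label{basic}\
\begin{enumerate}[(i)]
\item If $I\supset[x-R,x+R]$ and $R\ge10t$, then
$(u^{I,+}-u^{I,-})(x,t)\le4e^{-2R}$.
\item For $|I|\ge1$ and $\e>0$, at every space-time point,
\[
\E[u^{I,\pm,\e}-u^{I,\pm}]\le C|I|\e,\qquad
\E[u^\e-u]\le C|I|\e+\E[u^{I,+}-u^{I,-}].
\]
\item Let $z\ge0$ be a random $1$-Lipschitz function with $\E z\le\delta$ within
distance $1$ of an interval $J$. Then $\P(\sup_Jz\ge\eta)\le(|J|+2)\delta/\eta^2$
for $\eta\le1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Since $f'\le\frac12$, comparison with the heat equation bounds the difference
by $4e^{t/2-R^2/4t}$.

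(ii) By (H1), raising $O(|I|)$ of the $\xi_k$ by $C\e$ raises $u_0$ by at least $\e$
on $I$. By (H2) this changes their joint law by at most $C|I|\e$ in total variation.
So there is a copy $r_0'$ of $r_0$ such that $r_0'\ge r_0+\e$ on $I$ with probability
at least $1-C|I|\e$. This gives the first bound. For the second, use
$u^\e\le u^{I,+,\e}$.

(iii) On this event the integral of $z$ over the enlarged interval is at least
$\eta^2$.
\end{proof}

The difference of two admissible functions is $1$-Lipschitz, so (iii) applies to
ordered solutions.

\subsection{Long domains and characteristic time scales}

\begin{Lemma}[Survival of a domain]\label{drop}
Let $u$ be an admissible solution and $y=e^{-r}$.
\begin{enumerate}[(i)]
\item If $y(x,0)\le a\cosh(x-m)+b$ on $\R$, with $0<a\le\frac1{32}$ and
$0\le b\le\frac1{32}$, then $y(x,t)\le3a\cosh(x-m)+be^{-t/2}$ for $t\le(16a)^{-2}$.
\item If $r(\cdot,0)\ge5$ on $[m-h,m+h]$, then $r(x,t)\ge h-|x-m|$ for
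$2h\le t\le e^{2h}$.
\end{enumerate}
The same statements hold for $-r$.
\end{Lemma}

\begin{proof}
Equation \eqref{req} reads
$\mathcal Ny:=y_t-y_{xx}+y-2(y^2-y_x^2)/(1+y)=0$. For
$Y=A(t)\cosh(x-m)+B(t)$ with $A,B>0$,
\[
\mathcal NY\ge(\dot A-4AB)\cosh(x-m)+\dot B+B-2A^2-2B^2.
\]
Take $B=be^{-t/2}+16a^2\le\frac14$ and $A=a\exp(4\int_0^tB)$. For $t\le(16a)^{-2}$
we have $A\le2a$ and $\dot B+B-2B^2\ge\dot B+B/2=8a^2$. So $\mathcal NY\ge0$, and (i)
follows by comparison. In (ii), the Lipschitz bound gives the assumption of (i)
with $a=2e^{-5-h}$ and $b=e^{-5}$. For $2h\le t\le e^{2h}$ we obtain
$y\le7e^{-5}e^{|x-m|-h}$.
\end{proof}

The next lemma says that long domains, of either sign, shield the region between
them. The shielding is not exact, and we absorb the error in the bias. The
subsolution is in the spirit of \cite{FM}.

\begin{Lemma}[Screening]\label{screen}
There is a constant $C_*$ with the following property. Let $1\le t_0<\dots<t_k$,
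let $0<4h_i\le t_{i+1}-t_i$, and let $I\supset J_0\supset\dots\supset J_k$ be
intervals with $|I|\ge1$. Let $\beta,\e>0$ satisfy
\[
C_*\Big(\beta+\sum_{i<k}t_{i+1}e^{-2h_i}\Big)\le\e\le1 .
\]
Let $\cE$ be the event that
\begin{enumerate}[(a)]
\item $u-u^{I,-}\le\beta$ on $J_0$ at time $t_0$;
\item for each $i<k$, both the left and the right component of
$J_i\setminus J_{i+1}$ contain an interval $[m-h_i,m+h_i]$ with $|r(m,t_i)|\ge h_i$.
\end{enumerate}
Then $\E[(u-u^{I,-})(x,t)\one_\cE]\le C|I|\e$ for $x\in J_k$ and $t\in[t_0,t_k]$.
\end{Lemma}

\begin{proof}
Let $\tilde u=u^{I,-,\e}$. By Lemma \ref{basic}(ii) it suffices to prove that, on
$\cE$, $\tilde u\ge u-\e$ in $J_k\times[t_0,t_k]$. We show by induction that
\begin{equation}\label{ind}
\tilde u\ge u^{[\alpha_i]}-\beta_i\quad\text{on $J_i$ at time }t_i,
\end{equation}
where $\alpha_0=\e$, $\beta_0=3\beta$, $\beta_{i+1}=Ce^{-2h_i}$ and
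$\alpha_i\ge\alpha_{i+1}\ge\alpha_i-C(\beta_i+t_{i+1}e^{-2h_i})$. If $C_*$ is large,
all $\alpha_i$ are nonnegative, and $\beta_i$ and $t_{i+1}e^{-2h_i}$ are as small as
needed below. For $i=0$, use \eqref{gain} and the fact that $u\mapsto u^{[\e]}$ is
$3$-Lipschitz.

Assume \eqref{ind}, write $h=h_i$, and count time from $t_i$. Let $m<m'$ be the two
points given by (b). By Lemma \ref{drop}(i) with $a=2e^{-h}$ and $b=0$, throughout
the step
\begin{equation}\label{tent}
e^{-\chi r(x,t)}\le6e^{|x-m|-h},
\end{equation}
where $\chi$ is the sign of $r(m,0)$. We claim that, for all $\alpha\in[0,1]$,
\begin{equation}\label{bc}
\tilde u(m,t)\ge u^{[\alpha]}(m,t)-36e^{-h}-2\beta_ie^{-t/2}.
\end{equation}
If $\chi=-1$, the right side is at most $-1$ by \eqref{tent}. If $\chi=1$, then
\eqref{ind} gives $e^{-\tilde r(x,0)}\le2e^{|x-m|-h}+\beta_i$ for $|x-m|\le h-5$. By
the Lipschitz bound, $e^{-\tilde r(x,0)}\le6e^{-h}\cosh(x-m)+\beta_i$ on $\R$. Now
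\eqref{bc} follows from Lemma \ref{drop}(i) and $1-\tilde u\le2e^{-\tilde r}$. The
same estimates hold at $m'$.

On $[m,m']$ define $U=u^{[\alpha(t)]}-B(t)-H(x)$, where
\[
H=36e^{-h}(e^{m-x}+e^{x-m'}),\qquad B=2\beta_ie^{-t/2}+C_1e^{-2h},\qquad
\dot\alpha=-3B,
\]
and $\alpha(0)=\alpha_i$. Let $\omega$ refer to $u^{[\alpha(t)]}$. By \eqref{tent},
$H\omega+H^2\le Ce^{-2h}$. Also $f(v)-f(v-\eta)\le\eta f'(v)+\frac32\eta^2$ for
$|v|\le1$ and $\eta\ge0$. Therefore
\begin{align*}
U_t-U_{xx}-f(U)&\le\dot\alpha\,\omega-\dot B+H+(B+H)(3\omega-1)+3B^2+3H^2\\
&=-\dot B-B+3B^2+3H\omega+3H^2\le0,
\end{align*}
provided $C_1$ is large and $B\le\frac16$. By \eqref{ind} and \eqref{bc},
$\tilde u\ge U$ on the parabolic boundary, and hence throughout the step. On
$J_{i+1}\subset[m+h,m'-h]$ we have $H\le72e^{-2h}$. The step lasts at least $4h$, so
\eqref{ind} holds for $i+1$. At intermediate times we have $B+H\le\e$ on $J_{i+1}$,
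which completes the proof.
\end{proof}

\subsection{A Lyapunov functional}
Let $\varphi=\partial_\theta r^\theta$ be the response to the bias. By \eqref{gain},
$\varphi\ge1$. For a random function $F$, put
$\langle F\rangle=\lambda^{-1}\E\int_0^\lambda F\,dx$.

\begin{Proposition}\label{lyap}
Let $\theta\in[0,1]$, and let $u,r,\omega$ refer to $u^\theta$. Uniformly in $\theta$
and in $t\ge t'\ge1$,
\begin{gather}
\int_1^\infty\Big\langle\varphi^{-1/4}\omega^2
\big(r_{xx}^2+(1-r_x^2)^2\big)\Big\rangle\,dt\le C,\label{L1}\\
\Big\langle\varphi(\cdot,t)^{-1/4}\,\one_{\{|r(\cdot,t)|\le1\}}\,
e^{c|r(\cdot,t')|}\Big\rangle\le C.\label{L2}
\end{gather}
\end{Proposition}

\begin{proof}
Put $p=r_x$, $q=1+p$ and $n=1-p$. By the strong maximum principle, $q>0$. On compact
time intervals in $[1,\infty)$, the functions $r,\varphi$ and their derivatives are
bounded by deterministic constants. This justifies the expectations below.

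Let $\cD=\partial_t-\partial_{xx}+2up\,\partial_x$. Differentiating \eqref{req} gives
$\cD p=\omega qn\,p$ and $\cD\varphi=\omega qn\,\varphi$. Put $P=p_x/q$,
$V=\varphi_x/\varphi$ and $X=x-r$. Then $X_x=n$ and
\[
\cD\log q=\omega np+P^2,\qquad \cD\log\varphi=\omega nq+V^2,\qquad \cD X=-un^2.
\]
Note that on an increasing kink $X$ is constant and equals the position of the
wall.

Let $d$ be the convolution of $|r(\cdot,t')|$ with a smooth probability density
supported in $[-3,3]$ and of total variation at most $1$. Then $|d'|,|d''|\le1$. For
a small constant $\gamma>0$ define
\[
\Theta=2\log q-\log\varphi+\gamma d(X),\qquad T=\Theta_x=2P-V+\gamma d'(X)n .
\]
The identities above give
\begin{equation}\label{DT}
\cD\Theta=-\omega n^2+2P^2-V^2-\gamma\big(ud'(X)+d''(X)\big)n^2 .
\end{equation}

Next let $w=\omega q=\omega+u_x$ and $S=P+un$. We have $w_x=w(P-up)$,
$u_t=w_x+uw=wS$ and $w_t=u_{xt}-uu_t$. Hence
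\[
(w^2)_t=2(w^2S)_x-2w^2S^2,
\]
which is the energy identity in the form of Bogomol'nyi \cite{Bo}. The density of
our functional is $F=w^2e^{\Theta/4}$. Using $F_x=F(2P-2up+T/4)$ and
$\Theta_t=T_x-2upT+\cD\Theta$, we find
\[
F_t-\big(F(2S+T/4)\big)_x
=F\Big[-2S^2-\tfrac12ST-\tfrac1{16}T^2-\tfrac12PT+\tfrac14\cD\Theta\Big].
\]
Insert \eqref{DT} and $V=2P-T+\gamma d'(X)n$. The bracket becomes
\[
-S^2-(S+T/4)^2-\tfrac14\big(P^2+(P-T)^2+\omega n^2\big)+O(\gamma)(n^2+P^2+T^2).
\]
Since $n^2=2\omega n^2+u^2n^2=2\omega n^2+(S-P)^2$, the negative terms control
$n^2+P^2+T^2$. For small $\gamma$ the bracket is thus at most $-c(P^2+n^2)$. The flux
term has zero average, by invariance of the law under $\lambda\Z$. Therefore
\begin{equation}\label{mono}
\langle F(\cdot,t)\rangle+c\int_{t'}^t\langle F(P^2+n^2)\rangle\,ds
\le\langle F(\cdot,t')\rangle .
\end{equation}

At time $t'$ we have $d(X)\le2|r|+3$, $\omega\le2e^{-|r|}$ and $\varphi\ge1$. So the
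right side of \eqref{mono} is at most $C$. Moreover
\[
F(P^2+n^2)\ge q^{1/2}\varphi^{-1/4}\omega^2\big(r_{xx}^2+(1-r_x^2)^2\big),
\]
and $d(X)\ge|r(x,t')|-4$ wherever $|r(x,t)|\le1$. This proves \eqref{L1} (with
$t'=1$) and \eqref{L2} for the integrands restricted to $\{p\ge0\}$. Reflecting $x$
gives the same bounds on $\{p\le0\}$.
\end{proof}

The response $\varphi$ cannot be large for most values of $\theta$. This turns the
proposition into information about the walls.

\begin{Corollary}\label{biased}
Let $\ell$ be large, $\Lambda\ge\ell^2$ and $0<\e\le1$, and assume that
\[
h_*:=\tfrac12\ell-\tfrac18\log(1/\e)-2\log\Lambda\ge1 .
\]
Let $\theta$ be uniform in $[0,\e]$ and independent of $u_0$. There is a
deterministic $\tau\in[e^\ell,2e^\ell]$ such that the zero set $Z^\theta$ of
$u^\theta(\cdot,\tau)$ has the following properties.
\begin{enumerate}[(i)]
\item With probability at least $1-C/\Lambda$, $|r_x^\theta(x,\tau)|\ge\frac12$
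whenever $|x|\le\Lambda$ and $|r^\theta(x,\tau)|\le h_*$. On this event the zeros in
$[-\Lambda,\Lambda]$ are at least $2h_*$ apart, and
$|r^\theta(x,\tau)|\ge\min\{\frac12\dist(x,Z^\theta),h_*\}$ for $|x|\le\Lambda/2$.
\item For each $t'\in[1,\tau]$, with probability at least $1-C/\Lambda$, every
$x\in Z^\theta\cap[-\Lambda,\Lambda]$ satisfies $|r^\theta(x,t')|\le C\log(\Lambda/\e)$.
\item An interval $J\subset[-\Lambda/2,\Lambda/2]$ with $|J|\ge1$ meets $Z^\theta$
with probability at most $C|J|/h_*+C/\Lambda$.
\end{enumerate}
\end{Corollary}

\begin{proof}
We drop the superscript $\theta$. Choose $\tau$ such that the integrand of
\eqref{L1}, averaged over $\theta$, is at most $Ce^{-\ell}$. At every point,
$\int_0^\e\varphi\one_{\{|r|\le\ell\}}d\theta\le2\ell$. By Markov's inequality, with
probability at least $1-C/\Lambda$, at time $\tau$
\[
\int_{-2\Lambda}^{2\Lambda}\varphi\one_{\{|r|\le\ell\}}\le\frac{\Lambda^3}{\e},\qquad
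\int_{-2\Lambda}^{2\Lambda}\varphi^{-1/4}\omega^2\big(r_{xx}^2+(1-r_x^2)^2\big)
\le\Lambda^2e^{-\ell}.
\]
Suppose that $|x|\le\Lambda$, $|r_x(x)|<\frac12$ and $h=|r(x)|\le\ell-1$. Then
$\int_x^{x+1}(|r_{xx}|+1-r_x^2)\ge\frac14$, and $\omega\ge ce^{-h}$ on $[x,x+1]$. The
Cauchy--Schwarz and Jensen inequalities give
$c\le e^{2h}\Lambda^2e^{-\ell}(\Lambda^3/\e)^{1/4}$, so $h>h_*$. The rest of (i)
follows because $r$ is $1$-Lipschitz and has a critical point between any two
zeros.

For (ii), we may assume in addition that the integrand of \eqref{L2} has integral
at most $\Lambda^2$ over $[-2\Lambda,2\Lambda]$. If $x$ is a zero, the interval
$[x,x+1]$ contributes at least $e^{c(|r(x,t')|-1)}(\Lambda^3/\e)^{-1/4}$, by Jensen's
inequality.

For (iii), place $\lfloor h_*/(|J|+\lambda)\rfloor$ disjoint $\lambda\Z$-translates
of $J$ next to each other in an interval of length $h_*$. On the event in (i), at
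most one of them contains a zero.
\end{proof}

\section{Allen--Cahn flow and HCP: proof of Theorems \ref{range} and \ref{approx}}

Call $a>1$ a \emph{range exponent} if \eqref{rangeeq} holds. We first show that a
range exponent exists, and then that it can be lowered. We use Harris' inequality
\cite{Ha}: increasing events of independent real variables are positively
correlated.

\subsection{A polynomial range}

\begin{Lemma}\label{seed}
There is $p_1>0$ such that for every large $\ell$ there is $\tau\in[e^\ell,2e^\ell]$
with $\P(r(\cdot,\tau)\ge6\text{ on }[-\ell,\ell])\ge2p_1$.
\end{Lemma}

\begin{proof}
Apply Corollary \ref{biased} with $\Lambda=\ell^2$ and $\e=e^{-2\ell}$, so that
$h_*\ge\ell/5$. By (i) and (iii), for a small $c$ we have
$|r^\theta(\cdot,\tau)|\ge c\ell/2$ on $[-c\ell,c\ell]$ with probability at least
$\frac34$. Lemma \ref{basic}(i) and (ii), with $|I|=40e^\ell$, give
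$\E[u^\theta-u]\le Ce^{-\ell}$. By Lemma \ref{basic}(iii), $|r(\cdot,\tau)|\ge6$ on
$[-c\ell,c\ell]$ with probability at least $\frac23$. The two signs are equally
likely. Now apply Harris' inequality to a bounded number of translates.
\end{proof}

\begin{Proposition}\label{poly}
There exists a range exponent.
\end{Proposition}

\begin{proof}
Let $\ell_j=2^j$ and $t_j=3e^{\ell_j}$, and let $\tau_j$ be given by Lemma
\ref{seed}. Fix a large $j_0$. Put $\rho_j=\rho Q^j$, where $Q\ge4$ and
$\rho\ge t_{j_0}^2$ will be chosen below. Consider the increasing events
\[
G_j=\big\{r^{[-\rho_j,\rho_j],-}(\cdot,\tau_j)\ge5\text{ on }[-\ell_j,\ell_j]\big\}.
\]

\emph{Step 1.} Suppose that $\P(G_i)\ge p_1$ for $j_0\le i\le j$. Let $K\ge1$ and
$M\ge9$ be integers, where either $M=9$ or $j$ is large in terms of $M$. Let
$I=[-12K\rho_j,12K\rho_j]$. We claim that there is an event $\cE$ such that, for
$|x|\le\rho_j$ and $t\le t_{j+1}$,
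\begin{equation}\label{step}
\P(\cE^c)\le2\sum_{n\ge1}(1-p_1^{3M})^{Kn},\qquad
\E[(u-u^{I,-})(x,t)\one_\cE]\le C_MK\rho_j^{(3-M)/2}.
\end{equation}
Here $C_M$ does not depend on $\rho,Q,K,j$.

Let $i_0$ be the largest $i\le j+1$ with $t_i\le\sqrt{\rho_j}$; then $i_0\ge j_0$. By
Lemma \ref{basic}(i), $u-u^{I,-}\le\beta:=e^{-\rho_j}$ for $|x|\le10K\rho_j$ and
$t\le t_{i_0}$. This proves the claim if $i_0=j+1$. Otherwise
$t_{i_0}^2\ge t_{i_0+1}>\sqrt{\rho_j}$. With $h_i=M\ell_i$ it follows that
\[
\sum_{i=i_0}^jt_{i+1}e^{-2h_i}\le C_M\rho_j^{(1-M)/2}.
\]
Let $J_{j+1}=[-\rho_j,\rho_j]$. For $i_0\le i\le j$, obtain $J_i$ from $J_{i+1}$ by
adding on each side $K(j+1-i)$ slots of length $5\rho_i$. Since $Q\ge4$, we have
$J_{i_0}\subset[-10K\rho_j,10K\rho_j]$.

Let $m$ be the center of a slot. The intersection of $3M$ suitable
$\lambda\Z$-translates of $G_i$ implies $r(\cdot,\tau_i)\ge5$ on $[m-h_i,m+h_i]$, and
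hence $r(m,t_i)\ge h_i$ by Lemma \ref{drop}(ii). By Harris' inequality this
intersection has probability at least $p_1^{3M}$. The events attached to different
slots are independent. Lemma \ref{screen} now gives \eqref{step}.

\emph{Step 2.} Take $M=9$. Choose $K$ so that the first bound in \eqref{step} is at
most $p_1/2$, and put $Q=12K$. Then $I=[-\rho_{j+1},\rho_{j+1}]$. By Lemmas
\ref{seed} and \ref{basic}(iii),
\[
\P(G_{j+1})\ge2p_1-p_1/2-CK\rho_j^{-2}\ge p_1
\]
if $\rho$ is large. For large $\rho$ we also have $\P(G_{j_0})\ge p_1$, by Lemma
\ref{basic}(i). So $\P(G_j)\ge p_1$ for all $j\ge j_0$.

\emph{Step 3.} Keep $\rho$ and $Q$ fixed. Given $L$, choose $j$ with
$\ell_j\le L<\ell_{j+1}$. Apply \eqref{step} with $K=\ell_j$ and with $M$ arbitrarily
large. By stationarity and symmetry, $2+\log_2Q$ is a range exponent.
\end{proof}

\subsection{The zeros of the unbiased solution}
A polynomial range allows us to remove a polynomially small bias.

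\begin{Proposition}\label{zeros}
Let $a$ be a range exponent, $0<b<1/a$, and $A,N\ge1$. For every large $\ell$ there
is $\tau(\ell)\in[e^\ell,2e^\ell]$ such that the zero set $Z$ of $u(\cdot,\tau(\ell))$
satisfies:
\begin{enumerate}[(i)]
\item With probability at least $1-\ell^{-A}$, the zeros in $[-\ell^A,\ell^A]$ are
simple and at least $\ell-\log^2\ell$ apart, and
$|r(x,\tau(\ell))|\ge\min\{\frac14\dist(x,Z),5\}$ in this interval.
\item If $k\le N$ and $x_1,\dots,x_k\in[-\ell^A,\ell^A]$ are at least $\ell/2$ apart,
then
\[
\P(Z\text{ meets each }[x_i,x_i+1])\le\ell^{-bk}.
\]
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\Lambda=\ell^{A+N+2}$, $\e=\Lambda^{-3}\ell^{-a}$, and $\ell'=\ell^{b'}$ with
$b<b'<1/a$. Apply Corollary \ref{biased} to $\ell$ and to $\ell'$, with the same
$\Lambda,\e,\theta$. We obtain times $\tau=\tau(\ell)$ and $\tau'$, with
$h_*=\ell/2-O(\log\ell)$ and $h_*'=\ell'/2-O(\log\ell)$. By Lemma \ref{basic}(ii) and
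\eqref{rangeeq}, $\E[u^\theta-u]\le C\Lambda^{-3}$ at both times.

Outside an event of probability $C/\Lambda$, the following therefore hold: part (i)
of the corollary at both times; part (ii) with $t'=\tau'$; and the bound
$0\le u^\theta-u\le1/\ell$ on $[-\Lambda,\Lambda]$ at both times. Second derivatives of
solutions are uniformly bounded for $t\ge1$, so also
$|u_x^\theta-u_x|\le C\ell^{-1/2}$. Hence $|r_x(\cdot,\tau)|\ge\frac14$ wherever
$|r(\cdot,\tau)|\le5$, and distinct zeros of $u$ are within $o(1)$ of distinct zeros of
$u^\theta$. This proves (i).

For (ii), let $I_i=[x_i-\ell/8,x_i+\ell/8]$ and
$J_i=[x_i-\log^2\ell,x_i+\log^2\ell]$. Since $(\ell'+1)^a=o(\ell)$, at a further cost
$C/\Lambda$ we may assume that $u-u^{I_i,-}\le1/\ell$ on $J_i$ at time $\tau'$. The
events
\[
E_i=\big\{\min\nolimits_{J_i}|u^{I_i,-}(\cdot,\tau')|\le\tfrac1{10}\big\}
\]
are independent. If $Z$ meets $[x_i,x_i+1]$, then $u^\theta(\cdot,\tau)$ has a zero $x$
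within distance $2$ of $x_i$, and $|r^\theta(x,\tau')|\le C\log\ell$. So
$u^\theta(\cdot,\tau')$ vanishes in $J_i$, and $E_i$ occurs. Conversely, off the
exceptional event, $E_i$ implies that $u^\theta(\cdot,\tau')$ vanishes within distance
$1$ of $J_i$. By Corollary \ref{biased}(iii), $\P(E_i)\le C\ell^{-b'}\log^2\ell$. The
probability in (ii) is thus at most
$(C\ell^{-b'}\log^2\ell)^k+C/\Lambda\le\ell^{-bk}$.
\end{proof}

\subsection{Proof of Theorem \ref{range}}
The iterates of the map $a\mapsto2-1/a$ on $(1,\infty)$ converge to $1$. By
Proposition \ref{poly} it therefore suffices to prove the following.

\begin{Proposition}
If $a$ is a range exponent, so is every $a'>2-1/a$.
\end{Proposition}

\begin{proof}
We may assume $a'<2$. Choose $2-a'<\kappa<b<1/a$, and fix $A$ and $x\in[0,\lambda]$.
Define
\[
\ell_0=L^{1/a},\qquad\ell_{i+1}=\ell_i+\ell_i^\kappa,\qquad t_i=3e^{\ell_i},\qquad
2h_i=\ell_i+3\ell_i^\kappa .
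\]
Let $k$ be the first index with $\ell_k\ge L$. Then $k\le CL^{1-\kappa}$.

Fix $i<k$ and consider the time $\tau(\ell_i)$. Suppose that some interval of length
$3N\ell_i$ in $[-L^2,L^2]$ has no zero-free subinterval of length
$\ell_i+4\ell_i^\kappa$. On the event of Proposition \ref{zeros}(i), it then contains
$N$ consecutive zeros whose gaps lie in $[\ell_i-\log^2\ell_i,\ell_i+4\ell_i^\kappa]$.
There are at most $CL^2(6\ell_i^\kappa)^N$ choices for the integer parts of these
zeros. By Proposition \ref{zeros}(ii), each choice has probability at most
$\ell_i^{-bN}$. Since $\kappa<b$ and $\ell_i\ge L^{1/a}$, we can take $N$ and the
exponent in Proposition \ref{zeros} so large that all these failures have total
probability $O(L^{-A})$.

Outside this event, every interval of length $3N\ell_i$ in $[-L^2,L^2]$ contains an
interval $[m-h_i,m+h_i]$ on which $|r(\cdot,\tau(\ell_i))|\ge5$. By Lemma
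\ref{drop}(ii), $|r(m,t_i)|\ge h_i$. Let $J_k=[x-1,x+1]$, and obtain $J_i$ by
extending $J_{i+1}$ by $3N\ell_i$ on each side. Then condition (b) of Lemma
\ref{screen} holds, and $|J_0|\le CL^{2-\kappa}=o(L^{a'})$.

Let $I=[x-L^{a'},x+L^{a'}]$. Since $(\log t_0)^a\le2L$ and $a$ is a range exponent,
$\E[u-u^{I,-}]$ is smaller than any power of $1/L$ near $J_0$ for $t\le t_0$. In
particular, condition (a) holds with $\beta=L^{-A-3}$ outside an event of
probability $O(L^{-A})$. Finally $t_{i+1}e^{-2h_i}=3e^{-2\ell_i^\kappa}$, so we may
take $\e=L^{-A-2}$. Lemma \ref{screen} gives $\E[u-u^{I,-}](x,t)=O(L^{-A})$ also for
$t_0\le t\le e^L$.
\end{proof}

\subsection{Proof of Theorem \ref{approx}}
By Theorem \ref{range} we can apply Proposition \ref{zeros} with $b=0.99$ and
$A=N=3$. Put $\ell_0=\lfloor L^{0.99}\rfloor$, $R=L^{0.995}$ and $\Delta=L^{1/2}$. With
probability tending to one, Proposition \ref{zeros}(i) holds for all integers
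$\ell\ge\ell_0$. We work on this event.

\emph{Step 1: the coloring.} Let $I_k=[\lambda k-R,\lambda k+R]$. Let $\chi_k$ be the
sign of $(u^{I_k,+}+u^{I_k,-})(\lambda k,\tau(\ell_0))$, decided by a fair coin if this
number vanishes. Let $U_k$ be independent uniform variables in $[0,1]$, and set
$\sigma^L=\chi_k$ on $[\lambda(k+U_k),\lambda(k+1+U_{k+1}))$. This coloring is generic,
sign symmetric and $\lambda\Z$-stationary, and its range of dependence is at most
$3R=o(L)$. So $\sigma^L(L\,\cdot)$ satisfies the assumptions of Theorem \ref{univ}.

That theorem is proved independently in Section \ref{sec:final}. It shows that,
with probability arbitrarily close to one, the domains of $\Phi_{sL}\sigma^L$ which
meet $[-2KL,2KL]$ lie in a window $[-K'L,K'L]$ with $K'$ fixed. By Theorem
\ref{range}, with probability tending to one, $\chi_k$ is the sign of
$u(\lambda k,\tau(\ell_0))$ for all $|k|\le L^2$ such that $\lambda k$ is at distance at
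least $\lambda/3$ from the zeros. In the window, the walls of $\sigma^L$ then
correspond bijectively to the zeros of $u(\cdot,\tau(\ell_0))$, with displacements at
most $3\lambda$. There are at most $CL^{0.01}$ of them.

\emph{Step 2: there are no near ties.} By Proposition \ref{zeros}(ii), the
probability that the window contains walls $x<y<z$ with $|x+z-2y|\le\Delta$ is at
most $CL^2\Delta\ell_0^{-3b}+o(1)=o(1)$. The probability that it contains two walls
whose distance is within $\Delta$ of $sL$ is at most
$CL\Delta\ell_0^{-2b}+o(1)=o(1)$. We exclude both events.

\emph{Step 3: the solution follows the moves.} Take a domain of $\Phi_{sL}\sigma^L$
in the window. Reduce it to one block by always removing the shortest removable
block. The removed lengths then do not decrease. Indeed, a block which becomes
removable after the removal of $D$ either contains $D$, or was longer than a
neighbor of $D$.

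For a block $J$ met in this reduction, let $\chi$ be its color and $k$ the number of
domains of $\sigma^L$ in it. Let $s(J)$ be the maximum of $\ell_0$ and of the lengths
removed in forming $J$. Write $J^{(v)}$ for $J$ shortened by $v$ at both ends, and
put $C_2=3\lambda+25$. We claim that
\begin{equation}\label{follow}
\chi\,r(\cdot,t)\ge5\ \text{ on }J^{(C_2k)}\quad\text{if}\quad
s(J)+\Delta/4+3k\le\log t\le|J|-\Delta/4 .
\end{equation}
For $k=1$, we have $\chi r\ge5$ on $J^{(3\lambda+20)}$ at time $\tau(\ell_0)$, and
\eqref{follow} follows from Lemma \ref{drop}(ii).

Now let $J=J_1\cup J_2\cup J_3$ be formed by removing $J_2$. Then
$s(J)=\max(\ell_0,|J_2|)\le|J_2|+2\log^2L$, and $|J_1|,|J_3|\ge|J_2|+\Delta$ by Step 2.
Let $\ell=\lceil s(J)+\Delta/4+3(k-2)\rceil$. By induction, \eqref{follow} applies to
$J_1$ and $J_3$ at time $\tau(\ell)$. The gap between the two shortened intervals has
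length at most $|J_2|+2C_2k<\ell-\log^2\ell$. By Proposition \ref{zeros}(i) it
contains at most one zero, which would be simple. The signs at its two ends agree,
so it contains none. Hence $\chi r\ge5$ on $J^{(C_2(k-2)+20)}$ at time $\tau(\ell)$,
and Lemma \ref{drop}(ii) gives \eqref{follow}.

\emph{Step 4: conclusion.} For a domain $J$ of $\Phi_{sL}\sigma^L$, Step 2 gives
$s(J)\le sL-\Delta$ and $|J|\ge sL+\Delta$. So $\chi r\ge5$ on $J^{(L^{1/10})}$
whenever $|\log t-sL|\le\Delta/2$. Assertion (i) follows from Lemma \ref{drop}(ii),
applied at time $e^{sL}-2h$ with $h=|J|/2-L^{1/10}$.

For (ii), consider the interval of radius $2L^{1/10}$ around a wall. At time
$\tau(\lfloor sL\rfloor-1)$ it contains a single, simple zero. From then until time
$e^{sL}$, the solution has constant and opposite signs at its endpoints. For a
solution of $u_t=u_{xx}+c(x,t)u$ with $c$ bounded, the number of zeros in an interval
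does not increase as long as $u$ does not vanish at the endpoints \cite{An}. This
proves (ii). \qed

\section{Proof of Theorems \ref{univ}, \ref{main} and \ref{aging}}\label{sec:final}

In the first three subsections the $\sigma_n$ are as in Theorem \ref{univ}.
Translations and grids are tacitly rounded to multiples of $h_n$; the geometric
inequalities below leave room for this. By mixing, finitely many events determined
by fixed intervals at positive mutual distances are asymptotically independent.

\subsection{Cells exist at every scale}

\begin{Lemma}\label{exist}
Let $p_0=1/2000$ and $d>0$. For large $n$, with probability at least $p_0$,
$\sigma_n$ has a cell $[b,c]$ of color $+$ with $d/4<b<d/2$ and $d\le c-b\le3d$.
\end{Lemma}

\begin{proof}
The colors at $k$ fixed points agree with probability $2^{1-k}+o(1)$. So, with
probability tending to one, all domains which meet $[-2d,15d]$ are shorter than $d$.

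Let $W_i=[5id,(5i+3)d]$ for $i=0,1,2$, and let $Y_i$ be the largest length of a cell
contained in $W_i$. These variables are identically distributed. By comparing each
of them with their common median, we see that $Y_1\le\min(Y_0,Y_2)$ with probability
at least $\frac18-o(1)$. Assume that this happens.

Let $W$ be the smallest interval between walls which contains the three $W_i$.
Suppose that its final blocks, for $s=\infty$, are all shorter than $d$. The cells
realizing $Y_0$ and $Y_2$ lie in final blocks $B_0$ and $B_2$. Strictly between these
there is a final block $B_1\subset W_1$, and
$|B_1|\le Y_1\le\min(|B_0|,|B_2|)$. The shortest block strictly between $B_0$ and
$B_2$ is then removable, a contradiction.

So $W$ contains a cell of length at least $d$. A cell which is not a domain is the
union of three cells. Passing repeatedly to the longest of the three, as in
\cite{AL}, we reach a cell with length in $[d,3d]$. Finally, use sign symmetry and
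cover $[-2d,15d]$ by $100$ translates of $(d/4,d/2)$.
\end{proof}

The cell in the lemma is a stable $d$-cell contained in $(d/4,7d/2)$. Hence, for
any interval $J$ and either color,
\begin{equation}\label{tail}
\limsup_n\P(J\text{ contains no stable $s$-cell of this color})
\le(1-p_0)^{\lfloor|J|/4s\rfloor}.
\end{equation}
By Lemma \ref{cells}, the sequence $\Phi_s\sigma_n$ is therefore tight. Fix a
countable set of scales which accumulates at $0$ and contains those of interest.
Along a subsequence, the $\Phi_s\sigma_n$ converge jointly to colorings $\Sigma_s$.
These are sign symmetric and jointly stationary under all translations. Their sets
of walls decrease with $s$. By \eqref{tail}, the length $D_s$ of the domain of
$\Sigma_s$ at the origin tends to zero in probability as $s\to0$. It remains to
identify this limit.

\subsection{The renewal property}

\begin{Proposition}
The walls of $\Sigma_s$ form a stationary renewal process.
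\end{Proposition}

\begin{proof}
By scaling we take $s=1$. Let $\cA$ be the set of right endpoints of stable
$1$-cells of $\sigma_n$, each carrying the color of its cell. We explore $\cA$ from
left to right. Fix $0<\kappa<\delta<\frac14$. Let $T_0=\min\cA\cap(0,\infty)$. Given
$T_k$, let $\chi_k$ be its color, let $x_k$ be the first point of $\kappa\Z$ with
$x_k\ge T_k$, and let $T_{k+1}=\min\cA\cap(x_k+\delta,\infty)$.

Let $w_1<w_2<\cdots$ be the positive walls of $\Phi_1\sigma_n$. They belong to $\cA$
and are at least $1$ apart, so the exploration visits each domain. If $k_i$ is the
$i$-th index $k$ with $\chi_{k+1}\ne\chi_k$, then $T_{k_i}\le w_i\le x_{k_i}+\delta$.
Hence
\begin{equation}\label{close}
|w_i-x_{k_i}|\le\delta .
\end{equation}

Call a coloring \emph{good} if it has a cell $[b,c]\subset(\kappa,\delta)$ of color
$+$ with $b+\kappa<c-b$. Apply Lemma \ref{exist} to each $d=20^{-i}\delta$ with $i\ge1$
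and $d\ge4\kappa$. The corresponding events concern separated intervals, and each
implies that $\sigma_n$ is good. So, for fixed $\delta$,
\begin{equation}\label{good}
\lim_{\kappa\to0}\limsup_n\P(\sigma_n\text{ is not good})=0 .
\end{equation}

Suppose that $\chi_k\sigma_n(x_k+\cdot)$ is good. By Lemma \ref{cells}(c), the cell
$x_k+[b,c]$ joins the stable cell which ends at $T_k$, so $x_k+c\in\cA$. By Lemma
\ref{cells}(d),
\[
(x_{k+1}-x_k,\ \chi_{k+1}\chi_k)=\Psi\big(\chi_k\sigma_n(x_k+\cdot)\big),
\]
where $\Psi$ is a fixed function of the restriction of a coloring to
$[\kappa,\infty)$. Put $\Psi=\dagger$ on colorings which are not good, and write
$\Psi_{k+1}$ for the right side above.

Once its values are prescribed, the history of the exploration up to step $k$ is an
event determined by $\sigma_n$ on $(-\infty,x_k]$. By mixing, stationarity and
symmetry, for $\psi_1,\dots,\psi_k\ne\dagger$,
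\[
\P(x_0=x,\Psi_1=\psi_1,\dots,\Psi_k=\psi_k)
=\P(x_0=x)\prod_{i\le k}\P(\Psi(\sigma_n)=\psi_i)+o(1).
\]
The variables $x_0$ and $\Psi(\sigma_n)$ take countably many values, and they are
tight by \eqref{tail}. Along a further subsequence, the exploration up to the first
$\dagger$ thus converges to one whose steps are i.i.d.\ and independent of $x_0$. In
the latter, count $\dagger$ as a step of length $\delta$ with a change of color. Then
$(x_{k_i})_{i\ge1}$ is a delayed renewal process.

Each step advances by at least $\delta$, and $w_j$ is tight. By \eqref{good}, the
limiting probability of meeting $\dagger$ before passing $w_j$ tends to zero with
$\kappa$. Now let $\kappa\to0$ and then $\delta\to0$ in \eqref{close}. It follows that
for $\Sigma_1$ the variables $w_1,w_2-w_1,\dots,w_j-w_{j-1}$ are independent, and that
the differences are identically distributed. This holds for every $j$, and
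$\Sigma_1$ is stationary.
\end{proof}

\subsection{Identification of the interval law}
Let $\mu_s$ be the interval law of $\Sigma_s$.

\emph{Step 1: $\mu_s$ has no atoms.} Suppose that $\mu_s(\{x\})>0$, and let
$J=(0,x/8)$. With some probability $c>0$, the coloring $\Sigma_s$ has walls at $a$
and $a+x$ for some $a\in J$. These are also walls of $\Sigma_{s'}$ for $s'<s$.
Consider the restrictions of $\Phi_{s'}\sigma_n$ to $J$ and to $x+J$. Replace each of
them by $0$ unless both adjacent intervals of length $x/8$ contain a stable
$s'$-cell. By Lemma \ref{cells}(b), the two resulting functions are determined by
$\sigma_n$ on separated intervals. So their joint limit points are independent. A
fixed point is almost surely not a wall of $\Sigma_{s'}$. By \eqref{tail} we conclude
that $c\le4(1-p_0)^{\lfloor x/32s'\rfloor}$, which is false for small $s'$.

\emph{Step 2: a cycle identity.} Let $\nu$ be a locally finite measure without
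atoms, supported in $(0,\infty)$ and away from $0$. Regard a word $(x_1,\dots,x_k)$ as
a sequence of domain lengths, with weight $\nu^{\otimes k}$. Let $m(\nu)$ be the image,
under total length, of the weight of all words which are cells. Then
\begin{equation}\label{cycle}
m(\nu)=\sum_{k\text{ odd}}\frac1k\,\nu^{*k}.
\end{equation}
Indeed, a cell has an odd number of domains. Arrange a generic word with $k$ odd on
a circle. Moves still commute, and one is available as long as there are at least
three blocks. So all maximal sequences of moves leave the same single wall. The
rotation of the word which starts at a given wall is a cell if and only if this
wall is the survivor. Thus exactly one of the $k$ rotations is a cell, and
\eqref{cycle} follows by exchangeability, as in Spitzer's lemma \cite{Sp}. For
Laplace transforms, \eqref{cycle} reads $\widehat{m(\nu)}=\artanh\hat\nu$. This is the
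transformation which linearizes the closed equation; see \cite{GM,FRT}.

\emph{Step 3: $\Sigma_s=\Phi_s\Sigma_{s'}$ for $s'<s$.} By Step 1, $\Sigma_{s'}$ is
generic and has no two walls at distance $s$. A cell of length at least $s$ has only
stable final blocks at scale $s$. Otherwise the shortest of these blocks would be
an end block, and it could never merge with its neighbor, which only grows. Since
$m(\mu_{s'})$ has unbounded support, $\Sigma_{s'}$ has stable $s$-cells arbitrarily far
in both directions. By Lemma \ref{cells}(b) they cover $\R$.

Realize the convergence almost surely. Each of these cells is certified by finitely
many strict inequalities between lengths. For large $n$, the corresponding union of
domains of $\Phi_{s'}\sigma_n$ is therefore a stable $s$-cell of $\sigma_n$, with the
same color. This proves the claim.

\emph{Step 4: an invariant.} Give words the weight $\mu_{s'}^{\otimes k}$, and let
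$\nu$ be the image under total length of the words which are stable $s$-cells. A
wall of $\Sigma_{s'}$ survives in $\Sigma_s$ if and only if one stable $s$-cell ends
there and another begins there. Under the Palm measure these two events are
independent, with probabilities $\pi_-,\pi_+>0$. The probability that the wall
survives and that the next survivor is at distance $dx$ is $\pi_-\nu(dx)\pi_+$. Hence
$\nu=\mu_s$.

By Step 3, a cell of length at least $s$ decomposes uniquely into stable $s$-cells,
and their lengths form a word which is a cell. Conversely, every such concatenation
is a cell. Therefore
\[
m(\mu_s)=\one_{[s,\infty)}\,m(\mu_{s'}).
\]
So there is a measure $m$ on $(0,\infty)$ with $m(\mu_s)=\one_{[s,\infty)}m$ for all
our scales $s$.

\emph{Step 5: conclusion.} The length $D_s$ has the size-biased law of $\mu_s$.
Differentiating $\widehat{m(\mu_s)}=\artanh\hat\mu_s$ gives
\[
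\int_{[s,\infty)}xe^{-zx}m(dx)=\frac{-\hat\mu_s'(z)}{1-\hat\mu_s(z)^2}
=\frac{\E e^{-zD_s}}{(1+\hat\mu_s(z))\,\E[(1-e^{-zD_s})/D_s]}.
\]
As $s\to0$ we have $D_s\to0$ in probability and $\hat\mu_s(z)\ge\E e^{-zD_s}\to1$. So
the right side tends to $1/(2z)$, and $m(dx)=dx/(2x)$. This is \eqref{law}, dilated
by $s$. All subsequential limits thus have the law described in Theorem \ref{univ},
which proves that theorem. \qed

\subsection{Proof of Theorems \ref{main} and \ref{aging}}
By Theorem \ref{univ}, the colorings $(\Phi_{sL}\sigma^L)(L\,\cdot)$ converge jointly
to the $\Sigma_s$, together with their walls. By Theorem \ref{approx}, with
probability tending to one, the zeros of $u(\cdot,e^{sL})$ in $[-KL,KL]$ correspond
bijectively to these walls, with displacements $o(L)$. Moreover
$u(\cdot,e^{sL})-\Phi_{sL}\sigma^L$ is uniformly small at distance larger than
$2L^{1/10}$ from the walls. This proves Theorem \ref{main} and Theorem
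\ref{aging}(i).

The origin is almost surely not a wall of $\Sigma_1$, so the limit in Theorem
\ref{aging}(ii) follows as well. For $s>1$, the jointly stationary colorings
$\Sigma_1$ and $\Sigma_s$ have different densities of walls. They therefore differ at
the origin with positive probability, and $\mathcal C(s)<1$. Finally, a domain of
length at least $s$ keeps its color under $\Phi_s$. Hence
$1-\mathcal C(s)\le2\P(D_1<s)$, which tends to zero as $s\downarrow1$. \qed

\section{Extensions}

\subsection{The equation with a small diffusion coefficient}
If $u$ solves \eqref{AC}, then $v(x,t)=u(\sqrt2x/\varepsilon,2t)$ solves
$v_t=\varepsilon^2v_{xx}+v-v^3$. Let $v_0$ satisfy (H1), (H2) and $|v_0|\le a_0<1$. Then
(H3) holds as soon as $\sqrt2\varepsilon\|v_0'\|_\infty\le1-a_0^2$. Theorems \ref{main}
and \ref{aging} hold for each such fixed $\varepsilon$, with length scale
$\varepsilon\log t/\sqrt2$.

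\subsection{The coalescence model with dependent lengths}
Let $\sigma$ be any generic, stationary, sign symmetric coloring with
$\alpha(d)\to0$ as $d\to\infty$. Apply Theorem \ref{univ} to its dilations. It shows
that $(\Phi_s\sigma)(s\,\cdot)$ converges in law to $\Sigma_1$ as $s\to\infty$. Thus the
limit found in \cite{NK,BDG,GM} for independent lengths needs neither independence
nor a rate of mixing.

\subsection{What is not covered}
The gradient bound in (H3) is used in \eqref{gain}, and the computation in
Proposition \ref{lyap} uses the cubic nonlinearity. We expect that neither is
necessary, but we have not proved this. We also make no claim about the persistence
exponent computed in \cite{BDG}, which concerns events of vanishing probability.

\end{document}
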